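# The dimension of the variety of polynomial automorphisms of bounded degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$ and all sufficiently large $d$, we show that the variety of polynomial automorphisms of $\mathbf C^n$ of degree at most $d$ has dimension $\binom{d+n}{n-1}+n^2$. It has a single component of this dimension. This component consists of the automorphisms that are triangular up to affine changes of coordinates in the source and the target. The proof attaches a fibration by rational curves to every birational map that depends on enough parameters.

**Contents.** Introduction. 1. Maps of bounded degree. 2. Birational maps with many moduli. 3. Presentation of the result. 4. Proof of the result.

## Introduction

The polynomial automorphisms of $\mathbf C^n$ of degree at most $d$ form an algebraic variety $\mathcal G_{n,d}$ (see [BCW], [FK]). In the plane it is understood through the amalgamated product structure of the group. Friedland and Milnor [FM] stratified it by polydegree, and its dimension is $d+6$ for $d\ge2$ ([Fu], and [DY] in any characteristic). The number of its components is estimated in [CCMMM]. The analogous dimension problem for plane Cremona maps is solved in [BCM].

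For $n\ge3$ no such structure is available, and by Shestakov and Umirbaev [SU] the affine and triangular maps do not even generate the group when $n=3$. There are classifications in small degree, such as [BvS]. As far as we know, not even the order of growth of $\dim\mathcal G_{n,d}$ had been determined. The obvious bounds are of order $d^{n-1}$ and $d^n$.

We compute this dimension exactly for every $n$ and all large $d$, and we identify the largest component (Theorem 3.2.1). No generators of the group are used. The threshold on $d$ is not made explicit, and small degrees remain open.

Several of the tools are borrowed. The use of Siu's inequality to compare degrees of rational maps follows Dang [Da]. The approximation of a linear system by a multiplier ideal comes from Demailly, Ein and Lazarsfeld [DEL]. Rational curves are produced by the theorem of Miyaoka and Mori [MM]. The differentiation argument in §2.3 is a variant of those in [Na] and [EKL]. Lemmas 1.4.1 and 1.5.1 are forms of the classical principle that equisingular deformations satisfy adjoint conditions.

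Part 1 contains notation and preliminary lemmas. Part 2 studies birational maps of degree $d$ with at least $\varepsilon d^{n-1}$ moduli. The theorem is stated in Part 3 and proved in Part 4.

## 1. Maps of bounded degree

### 1.1. Notation

We work over $\mathbf C$. We write $h_m(j)=\binom{j+m}{m}$ for the dimension of the space of forms of degree $j$ on $\mathbf P^m$. When $n$ is fixed we put $h=h_{n-1}$.

A *model* is a smooth projective variety $X$ with a birational morphism $\sigma:X\to\mathbf P^n$. We put
$$H=\sigma^*\mathcal O(1),\qquad R=K_X+(n+1)H=\sum_E a_EE,$$
where $E$ runs over the exceptional prime divisors, so that $a_E\ge1$.

Let $g$ be a tuple, or a vector space, of forms of degree $e$ without common factor. On a high enough model, the ideal generated by $g$ is $\mathcal O(-B_g)$ with $B_g$ effective and exceptional. The *moving part* $M_g=eH-B_g$ is then base point free. We pass to higher models without comment. For divisor classes, $A\le B$ means that $B-A$ is pseudo-effective.

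### 1.2. Number of moduli

The letter $k$, with or without indices, denotes an algebraically closed subfield of $\mathbf C$ of finite transcendence degree. For a tuple $g$ of polynomials, $k\langle g\rangle$ is the algebraic closure of the field generated over $k$ by the coefficients of $g$.

**Definition 1.2.1.** The *number of moduli* of $g$ over $k$ is $\delta(g/k)=\operatorname{trdeg}_k k\langle g\rangle$. We write $\delta(g)=\delta(g/\overline{\mathbf Q})$.

The dimension of a constructible set defined over $\mathbf Q$ is the maximum of $\delta$ on its complex points. For $k\subset k'$ we have
$$\delta(g/k)\le\operatorname{trdeg}_kk'+\delta(g/k').$$

A derivation $\theta$ of $\mathbf C$ acts on polynomials and rational functions through their coefficients. The values of $\theta$ on a transcendence basis can be prescribed freely. Hence
$$V(g/k)=\{\theta g:\theta\in\operatorname{Der}_k(\mathbf C)\}$$
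is a complex vector space of dimension $\delta(g/k)$.

### 1.3. Results used

**Siu's inequality** [La, 2.2.15]. If $A,B$ are nef on a projective variety of dimension $m$ and $A^m>0$, then
$$(A^m)\,B\le m\,(A^{m-1}\cdot B)\,A.\tag{1}$$
In particular, nef classes $A,B,B'$ on a surface satisfy
$$(A^2)(B\cdot B')\le2(A\cdot B)(A\cdot B').\tag{2}$$

**Multiplier ideals** [La, Chapter 9], [DEL]. Let $\mathfrak a$ be the ideal sheaf generated by a tuple $g$ of forms of degree $e$ as above. For $c>0$ put $\mathcal J(\mathfrak a^c)=\sigma_*\mathcal O(R-\lfloor cB_g\rfloor)$, where $\sigma$ is a log resolution.

- (Nadel vanishing.) $H^i(\mathbf P^n,\mathcal J(\mathfrak a^c)(j))=0$ if $i>0$ and $j+n+1>ce$.
- (Subadditivity.) $\mathfrak a\subset\mathcal J(\mathfrak a^{1/r})^r$ for every integer $r\ge1$.

**Multiplicities** [La, 9.5.13]. For a nonzero form $G$, an exceptional divisor $E$ and a point $x\in\sigma(E)$,
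$$\operatorname{ord}_E(G)\le(a_E+1)\operatorname{mult}_x(G).\tag{3}$$

**Bend and break** [MM], [Ko, II.5.8]. Let $Y$ be smooth and projective of dimension $n$, let $A$ be nef, and let $\Gamma$ be an irreducible curve with $K_Y\cdot\Gamma<0$. Through every point of $\Gamma$ passes a rational curve $C$ with
$$A\cdot C\le2n\,\frac{A\cdot\Gamma}{-K_Y\cdot\Gamma}.$$
We also use that the general member of a covering family of rational curves has negative canonical degree [Ko, II.3].

### 1.4. Base loci and derivations

**Lemma 1.4.1.** *Let $Y$ be a model defined over $k$, and let $X$ be a model dominating $Y$. Let $g$ be a tuple of forms of the same degree without common factor. For every $\theta\in\operatorname{Der}_k(\mathbf C)$ and every prime divisor $E$ of $X$,*
$$\operatorname{ord}_E(\theta g_i)\ge\min_j\operatorname{ord}_E(g_j)-2\operatorname{ord}_E(K_{X/Y}).$$

*Proof.* Dehomogenize by a coordinate that does not vanish identically on $\sigma(E)$. If $E$ is not exceptional over $\mathbf P^n$, the minimum is zero and there is nothing to prove.

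If $E$ is the transform of an exceptional divisor of $Y\to\mathbf P^n$, it is defined over $k$. Its local ring is then stable under $\theta$ and has a uniformizer killed by $\theta$. So $\theta$ does not lower $\operatorname{ord}_E$.

In the remaining case $a=\operatorname{ord}_E(K_{X/Y})\ge1$. Choose étale coordinates $z_1,\dots,z_n$ at the generic point of $E$, with $z_1$ an equation of $E$. There is a derivation $\theta_0$ of $\mathcal O_{X,E}$ that agrees with $\theta$ on $\mathbf C$ and kills the $z_j$. Write $\theta=\theta_0+\sum c_j\,\partial/\partial z_j$.

Let $y_1,\dots,y_n\in k(Y)$ be étale coordinates at the centre of $E$ on $Y$. Since $\theta y_i=0$,
$$\sum_jc_j\,\frac{\partial y_i}{\partial z_j}=-\theta_0y_i\in\mathcal O_{X,E}.$$
The determinant of this system has order $a$, so $\operatorname{ord}_E(c_j)\ge-a$. Hence $\theta$ lowers $\operatorname{ord}_E$ by at most $a+1\le2a$. ∎

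### 1.5. Unirational hypersurfaces

**Lemma 1.5.1.** *Let $m\ge2$, and let $G$ be an irreducible form of degree $e$ defining a unirational hypersurface of $\mathbf P^m$. Then $\delta(G)\le(m+1)h_{m-1}(e)$.*

*Proof.* Let $S$ be a resolution of the hypersurface that is an isomorphism over its smooth locus. Let $\theta$ be a derivation of $\mathbf C$. Near a point of $S$, let $t_1,\dots,t_m$ be the pull-backs of the coordinates of a standard affine chart. Extend $\theta$ to a derivation $\theta_0$ of the local ring. From $G(t)=0$ we get
$$(\theta G)(t)=-\sum_i\partial_iG(t)\,\theta_0t_i.$$
The Poincaré residue of $\theta G\,dt_1\cdots dt_m/G$ is therefore
$$\sum_i\pm\,\theta_0t_i\;dt_1\wedge\cdots\wedge\widehat{dt_i}\wedge\cdots\wedge dt_m,$$
which is regular. These residues glue to a section $\eta$ of $K_S\otimes\mathcal O(m+1)$.

Let $A$ be a product of $m+1$ general linear forms, and suppose that $\theta G=AG'$. The rational top form $\eta/A$ is regular where $A\ne0$. It is also regular over the smooth locus, where it is the residue attached to $G'$. The remaining set has codimension at least two in $S$, so $\eta/A$ is holomorphic. It vanishes because $S$ is unirational. Thus $G$ divides $G'$, and $G'=0$.

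It follows that $V(G/\overline{\mathbf Q})$ injects into the space of forms of degree $e$ modulo $A$. That space has dimension at most $(m+1)h_{m-1}(e)$. ∎

## 2. Birational maps with many moduli

### 2.1. Hypotheses

Fix $n\ge2$ and $\varepsilon>0$. Let $f=(f_0,\dots,f_n)$ be forms of degree $d$, without common factor, that define a birational map of $\mathbf P^n$. Up to and including Proposition 2.6.1, we assume
$$\delta(f)\ge\varepsilon d^{n-1},$$
and that $d$ is large in terms of $n$ and $\varepsilon$. Bounded quantities, implied constants and the positive constants $c,c',\dots$ depend only on $n$ and $\varepsilon$.

**Notation.** Put $\tau=f\circ\sigma:X\to\mathbf P^n$ and $L=M_f=\tau^*\mathcal O(1)$. Let $d'$ be the degree of the inverse map. Then
$$L^n=1,\qquad H\cdot L^{n-1}=d',\qquad K_X\cdot L^{n-1}=-(n+1),\qquad R\cdot L^{n-1}=(n+1)(d'-1).$$

**Lemma 2.1.1.** *Let $U$ be a space of forms of degree $e$, without common factor, that defines a generically finite map. Then*
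$$\dim U-n\le n\,(M_U^{n-1}\cdot H)\,\frac{M_U\cdot L^{n-1}}{d'}\le n\,e^{n-1}\,\frac{M_U\cdot L^{n-1}}{d'}.$$

*Proof.* The image of the map is a nondegenerate $n$-fold in $\mathbf P^{\dim U-1}$, so $M_U^n\ge\dim U-n$. Apply (1) to $M_U$ and $H$, and intersect with $L^{n-1}$. This gives the first inequality. The second follows from $M_U\le eH$. ∎

Let $W$ be the span of the $f_i$ and of the entries of the elements of $V(f/\overline{\mathbf Q})$. Put $M=M_W$. Then $\dim W\ge\varepsilon d^{n-1}/(n+1)$, and $L+2R-M$ is effective by Lemma 1.4.1. Hence $M\cdot L^{n-1}\le2(n+1)d'$, and Lemma 2.1.1 gives
$$M^{n-1}\cdot H\ge c\,d^{n-1}.\tag{4}$$

### 2.2. Rational curves of bounded degree

**Proposition 2.2.1.** *There is a family of rational curves $C$ covering $X$ for which $H\cdot C$, $L\cdot C$ and $M\cdot C$ are bounded.*

*Proof.* We first approximate $f$ by a tuple $p$ with few moduli. Let $r$ be a positive integer, to be chosen, and put $e=\lceil d/r\rceil+1$. Let $\mathfrak a$ be the ideal sheaf generated by $f$, and put $\mathcal J=\mathcal J(\mathfrak a^{1/r})$.

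By Nadel vanishing and Castelnuovo–Mumford regularity, $\mathcal J(e-1)$ is globally generated. Let $p$ be a tuple of $n+1$ general sections of $\mathcal J(e)$. On a model where $\mathcal J$ becomes invertible, these sections generate it, and they define a generically finite map. The definition of $\mathcal J$ and subadditivity give, coefficient by coefficient,
$$\tfrac1rB_f-2R\ \le\ B_p\ \le\ \tfrac1rB_f.\tag{5}$$
In particular $M_p\le2H+\frac1rL+2R$, so
$$M_p\cdot L^{n-1}\le(2n+5)d'.\tag{6}$$

Let $U$ be spanned by the entries of $p$ and of the elements of $V(p/\overline{\mathbf Q})$. By Lemma 1.4.1 we have $M_U\le M_p+2R$, so $M_U\cdot L^{n-1}\le(4n+7)d'$. Lemma 2.1.1 gives
$$\delta(p)\le(n+1)\bigl(n+n(4n+7)e^{n-1}\bigr).$$
Choose $r$, depending only on $n$ and $\varepsilon$, so that $\delta(p)\le\frac\varepsilon2d^{n-1}$ for large $d$.

Put $k=\overline{\mathbf Q}\langle p\rangle$, so that $\delta(f/k)\ge\frac\varepsilon2d^{n-1}$. Let $Y$ be a model over $k$ on which $M_p$ is defined. We may assume that $X$ dominates $Y$. Let $\Gamma\subset Y$ be the image of the preimage under $\tau$ of a general line.

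Let $U'$ be spanned by the entries of $f$ and of the elements of $V(f/k)$. Lemma 1.4.1 gives $M_{U'}\le L+2K_{X/Y}$, whence
$$M_{U'}\cdot L^{n-1}\le1-2(n+1)-2K_Y\cdot\Gamma.$$
Since $\dim U'\ge\varepsilon d^{n-1}/(2n+2)$, Lemma 2.1.1 forces $-K_Y\cdot\Gamma\ge c'd'$. On the other hand, $(H+M_p)\cdot\Gamma\le(2n+6)d'$ by (6).

Bend and break now gives, through a general point of $Y$, a rational curve of bounded degree with respect to $H+M_p$. The Chow variety has countably many components, so we can extract a covering family from the transforms of these curves on $X$. Let $C$ be its general member.

The class $rM_p-L$ is effective by (5), so $L\cdot C$ is bounded. Since $K_X\cdot C<0$, we have $R\cdot C\le(n+1)H\cdot C$. Therefore $M\cdot C\le(L+2R)\cdot C$ is bounded as well. ∎

### 2.3. The fibration

Cut the family down to an irreducible subvariety of dimension $n-1$ of the Chow variety whose curves still cover $X$. Put
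$$\alpha=H\cdot C,\qquad\beta=L\cdot C,\qquad\mu=M\cdot C.$$

**Proposition 2.3.1.** *Exactly one curve of this family passes through a general point.*

*Proof.* Suppose not. On a small ball in $\mathbf P^n$, away from the base locus of $W$, we then find two everywhere independent holomorphic vector fields $\xi_1,\xi_2$ whose integral curves are pieces of curves of the family.

Let $\phi$ be the vector-valued function whose components are a basis of $W$, dehomogenized. Let $O_j$ be the span, over the meromorphic functions, of the partial derivatives of $\phi$ of order at most $j$. It does not depend on the local coordinates.

Along each curve of the family, the values of $\phi$ span a space of dimension at most $\mu+1$. So $\phi,\xi_i\phi,\dots,\xi_i^{\mu+1}\phi$ are dependent, and $\xi_i^a\phi\in O_\mu$ for all $a$.

In coordinates where $\xi_1$ is a coordinate field, it commutes with all partial derivatives. Hence $\xi_1^aO_j\subset O_{j+\mu}$, and
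$$\xi_1^a\xi_2^b\phi\in O_{2\mu}\qquad\text{for all }a,b\ge0.$$
At each point these vectors therefore span a space of dimension at most $\rho=\binom{n+2\mu}{n}$. Up to factorials, they are the Taylor coefficients of $\phi$ on the surface germ
$$S_w=\{\exp(t\xi_2)\exp(s\xi_1)w\}.$$
So $\phi(S_w)$ spans a space of dimension at most $\rho$.

As $w$ runs over a small transversal of dimension $n-2$, the $S_w$ foliate an open set. Choose $w_0$ for which the span of $\phi(S_{w_0})$ has maximal dimension. Choose at most $\rho$ points of $S_{w_0}$ whose images form a basis of this span. Through each of them take a linear subspace $\Lambda_i$ of codimension two, transverse to $S_{w_0}$.

For $w$ near $w_0$, the images of the nearby points of $\Lambda_i\cap S_w$ still span $\phi(S_w)$. A form of $W$ that vanishes on every $\Lambda_i$ thus vanishes on an open set. We get $\dim W\le\rho\,h_{n-2}(d)$, which is false for large $d$. ∎

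After a further blow-up we obtain a morphism $\pi:X\to Z$ whose general fibre is $C\simeq\mathbf P^1$. The field $\mathbf C(Z)$ is algebraically closed in $\mathbf C(\mathbf P^n)$.

### 2.4. Degree of the fibration

**Proposition 2.4.1.** *There are forms $q=(q_1,\dots,q_n)$ of bounded degree that define a dominant map $\mathbf P^n\dashrightarrow\mathbf P^{n-1}$, constant on the general fibre of $\pi$.*

*Proof.* For general $x\in\mathbf P^n$, let $C_x\subset\mathbf P^n$ be the image of the fibre through $x$. Let $e_0$ be the degree of the coprime forms that define the map sending $x$ to the Chow form of $C_x$. The image of this map has dimension $n-1$. It suffices to bound $e_0$ and to compose with a general projection.

Choose a very general pair consisting of a line $\ell$ and a hyperplane $P$. Let $\Sigma'\subset\mathbf P^n\times\ell$ be the surface swept out by the curves $C_x\times\{x\}$. Let $\Sigma$ be the minimal resolution of its normalization. Write $C$ for the fibre class of $\Sigma\to\ell$, and $s$ for the section $x\mapsto(x,x)$. On $\Sigma$ we have
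$$H\cdot C=\alpha,\qquad H\cdot s=1,\qquad H^2=e_0.$$
The last equality holds because both sides count the points $x\in\ell$ for which $C_x$ meets a general subspace of codimension two.

Let $M_\Sigma$ be the moving part of the pull-back of $W$ to $\Sigma$. It is nef, and $M_\Sigma\cdot C=\mu$. Since $\ell$ avoids the base locus of $W$, we also have $M_\Sigma\cdot s=d$. We estimate $M_\Sigma\cdot H$ from both sides.

*Upper bound.* A general linear projection maps $\Sigma'$ finitely and birationally onto a surface of bidegree $(\alpha,e_0)$ in $\mathbf P^2\times\ell$. The image is smooth at the general point of the image of $s$, because $x$ is a smooth point of $C_x$. By adjunction and minimality of the resolution,
$$K_\Sigma=(\alpha-3)H+(e_0-2)C-\Delta,$$
where $\Delta$ is effective and does not contain $s$. Put $t=\alpha+e_0$. Then $-s^2=K_\Sigma\cdot s+2\le t$.

The class $N=s+2tC$ is therefore nef, with $N^2\ge3t$ and $N\cdot H\le3t\alpha$. By (2),
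$$M_\Sigma\cdot H\le\frac{2(N\cdot M_\Sigma)(N\cdot H)}{N^2}\le2\alpha(d+2t\mu).$$

*Lower bound.* Let $D=\sigma^{-1}(P)$. We have $M^{n-2}\cdot H^2\le d^{n-2}$. Together with (4) and (1), this shows that $(M-c''dH)|_D$ is pseudo-effective.

The hyperplane $P$ cuts an irreducible curve on $\Sigma$. Its lift to $D$ has $H$-degree $e_0$ and $M$-degree at most $M_\Sigma\cdot H$. It passes through $\ell\cap P$, which is a very general point of $D$. So it meets the pseudo-effective class above non-negatively, and
$$M_\Sigma\cdot H\ge c''d\,e_0.$$

Combining the two bounds gives $c''de_0\le2\alpha\bigl(d+2\mu(\alpha+e_0)\bigr)$. Since $\alpha$ and $\mu$ are bounded and $d$ is large, $e_0$ is bounded. ∎

**Notation.** Put $k_1=\overline{\mathbf Q}\langle q\rangle$, a field of bounded transcendence degree. From now on $X\to Z\to\mathbf P^{n-1}$ is the Stein factorization of $q$. Thus $Z$ is normal and finite over $\mathbf P^{n-1}$. Both $Z$ and the rational map $\mathbf P^n\dashrightarrow Z$ are defined over $k_1$.

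### 2.5. The images of the fibres

Put $F_i=f_i/f_0$ for $1\le i\le n$. These functions are algebraically independent and generate $\mathbf C(\mathbf P^n)$. So each derivation $\theta$ of $\mathbf C$ determines a unique rational vector field $v_\theta$ with
$$v_\theta(F_i)=\theta F_i\qquad(1\le i\le n).$$

**Proposition 2.5.1.** *There is a field $k_2\supset k_1$ of transcendence degree $O(d^{n-2})$ such that $v_\theta$ is tangent to the fibres of $\pi$ for every $\theta\in\operatorname{Der}_{k_2}(\mathbf C)$.*

*Proof.* The map $\tau$ sends the generic fibre of $\pi$ birationally onto a curve $\Xi$ of degree $\beta$ over the field $\mathbf C(Z)$. Let $\Phi$ be its Chow form. It has bidegree $(\beta,\beta)$ in a pair of linear forms. We regard its coefficients as sections of a divisor class on $Z$ without common divisorial zero.

Take a general pair of linear forms, with zero locus $\Lambda$. Let $D_\Lambda$ be the zero divisor on $Z$ of the value $\Phi(\Lambda)$. A prescribed prime divisor of $Z$ does not occur in $D_\Lambda$ for general $\Lambda$. So every component of $D_\Lambda$ meets a fixed dense open set over which $\Phi$ specializes to the Chow form of the image of the fibre.

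It follows that the support of $D_\Lambda$, if not empty, is $\pi(\tau^{-1}\Lambda)$. By Bertini's theorem, $\tau^{-1}\Lambda$ is irreducible and birational to $\Lambda$. Hence $D_\Lambda$ lies over a unirational hypersurface of $\mathbf P^{n-1}$ of degree at most $L^2\cdot M_q^{n-2}$.

Apply (2) to $L$, $H$ and $M_q$ on a general surface of class $M_q^{n-2}$. Since $M_q^{n-1}$ is a positive multiple of the fibre class, we get
$$L^2\cdot M_q^{n-2}\le\frac{2\beta}{\alpha}\,L\cdot H\cdot M_q^{n-2}\le2\beta\,d\,e_0^{n-2}=O(d).$$
By Lemma 1.5.1, the hypersurface is defined over a field of transcendence degree $O(d^{n-2})$. This also holds for $n=2$, where the hypersurface is a point. Since $Z\to\mathbf P^{n-1}$ is defined over $k_1$, the same bound holds for $D_\Lambda$.

Choose boundedly many general pairs $\Lambda_0,\Lambda_1,\dots$ such that a form of bidegree $(\beta,\beta)$ is determined by its values on them. Let $k_2\supset k_1$ be a field of definition of these pairs and of the divisors $D_{\Lambda_j}$. The function $\Phi(\Lambda_j)/\Phi(\Lambda_0)$ has its divisor defined over $k_2$, so it is a constant times an element of $k_2(Z)$. Adjoin these constants to $k_2$. The transcendence degree is still $O(d^{n-2})$.

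Now $\Phi/\Phi(\Lambda_0)$ has coefficients in $k_2(Z)$. Therefore $\Xi$ is defined over $k_2(Z)$.

Let $\theta\in\operatorname{Der}_{k_2}(\mathbf C)$. It kills $k_2(Z)$. So every affine equation $G$ of $\Xi$ over $k_2(Z)$ satisfies
$$\sum_i\partial_iG(F)\,\theta F_i=0.$$
These equations generate the ideal of the point $(F_1,\dots,F_n)$ over $\mathbf C(Z)$. Hence there is a $\mathbf C(Z)$-derivation of $\mathbf C(\mathbf P^n)$ sending $F_i$ to $\theta F_i$. It equals $v_\theta$. ∎

### 2.6. Maps with prescribed Jacobian

In the chart $x_0=1$, write
$$\omega=dF_1\wedge\dots\wedge dF_n=\operatorname{Jac}(f)\,dx_1\wedge\dots\wedge dx_n.$$

**Proposition 2.6.1.** *Let $k\supset k_2$ be a field over which $f_0$ and $\operatorname{Jac}(f)$ are defined.*

1. *The field $v_\theta$ preserves $\omega$ for every $\theta\in\operatorname{Der}_k(\mathbf C)$.*
2. *There is a subspace $U\subset W$ of dimension $\delta(f/k)$ such that the ratio of any two of its nonzero elements lies in $\mathbf C(Z)$.*
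3. *Restriction to a general hyperplane is injective on $U$. In particular $\delta(f/k)\le h(d)$.*

*Proof.* The Lie derivative of $\omega$ along $v_\theta$ is
$$\sum_idF_1\wedge\dots\wedge d(\theta F_i)\wedge\dots\wedge dF_n=\theta(\operatorname{Jac}f)\,dx_1\wedge\dots\wedge dx_n=0.$$
This proves the first assertion.

We may assume that some $v=v_\theta$ is nonzero. By Proposition 2.5.1, any other such field is $\varphi v$ with $\varphi$ a rational function. Since both fields preserve $\omega$, we have $0=d(\varphi\,\iota_v\omega)=v(\varphi)\,\omega$. Thus $\varphi\in\mathbf C(Z)$.

Now $\theta f=f_0\cdot(0,v_\theta F_1,\dots,v_\theta F_n)$. So all elements of $V(f/k)$ are proportional over $\mathbf C(Z)$. Projection to a suitable entry identifies $V(f/k)$ with a space $U$ as required.

Finally, a general hyperplane dominates $Z$. No nonzero element of $\mathbf C(Z)$ vanishes along it, and neither does a fixed nonzero element of $U$. This gives the injectivity. ∎

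The next statement no longer assumes the hypotheses of §2.1.

**Corollary 2.6.2.** *Let $n\ge2$, and let $f$ be a tuple of coprime forms of degree at most $d$ defining a birational map of $\mathbf P^n$. If $f_0$ and $\operatorname{Jac}(f)$ are defined over $k_0$, then*
$$\delta(f/k_0)\le h_{n-1}(d)+O(d^{n-2}),$$
*with an implied constant depending only on $n$.*

*Proof.* We may assume that the degree is $d$. The claim is clear if $d$ is bounded or if $\delta(f)\le d^{n-1}/(n-1)!$. Otherwise the hypotheses of §2.1 hold with $\varepsilon=1/(n-1)!$. Apply Proposition 2.6.1 to the algebraic closure of $k_0k_2$. ∎

## 3. Presentation of the result

### 3.1. Triangular automorphisms

An automorphism of $\mathbf C^n$ is *triangular* if its $i$-th component has the form $c_ix_i+p_i(x_1,\dots,x_{i-1})$ with $c_i\ne0$.

**Notation.** Let $\mathcal T_{n,d}\subset\mathcal G_{n,d}$ be the set of maps $A\circ T\circ A'$, where $A,A'$ are affine automorphisms and $T$ is triangular of degree at most $d$. Put
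$$D_n(d)=\binom{d+n}{n-1}+n^2.$$
Then $D_2(d)=d+6$ and
$$D_n(d)=D_{n-1}(d)+h_{n-1}(d)+2n-1.\tag{7}$$

**Proposition 3.1.1.** *For $d\ge3$, the set $\mathcal T_{n,d}$ is closed in $\mathcal G_{n,d}$ and irreducible of dimension $D_n(d)$.*

*Proof.* Consider the triples $(F,E_\bullet,E'_\bullet)$ where $F\in\mathcal G_{n,d}$, where $E_\bullet,E'_\bullet$ are complete flags of linear forms, and where $F^*E'_i\subset\mathbf C[E_i]$ for all $i$. The Jacobian of $F$ is constant, so this condition says that $F$ is triangular in bases adapted to the flags.

These triples form a bundle over the product of two flag varieties. Its fibre is irreducible of dimension
$$n+\sum_{j=0}^{n-1}h_j(d)=n+\binom{d+n}{n-1}.$$
The total space is therefore irreducible of dimension $D_n(d)$. It is proper over $\mathcal G_{n,d}$, with image $\mathcal T_{n,d}$. It remains to find one $F$ that admits only one pair of flags.

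Take $F_1=x_1$ and
$$F_i=x_i+x_{i-1}^d+x_{i-1}^{d-2}(x_1^2+\dots+x_{i-2}^2)\qquad(i\ge2).$$
Let $\lambda$ be a linear form whose last nonzero coefficient has index $i$. The degree $d$ part of $\lambda\circ F$ involves only $x_1,\dots,x_{i-1}$, and its derivatives in these variables are linearly independent. So $\langle x_1,\dots,x_{i-1}\rangle$ is the smallest space of linear forms in which it can be written.

For any admissible pair of flags and any $\lambda\in E'_j$, this degree $d$ part lies in $\mathbf C[E_{j-1}]$. This forces $E'_\bullet$, and then $E_\bullet$, to be the standard flag. ∎

### 3.2. Statement of the result

**Theorem 3.2.1.** *For every $n\ge2$ there is an integer $d_0(n)$ such that, for $d\ge d_0(n)$,*
$$\dim\mathcal G_{n,d}=\binom{d+n}{n-1}+n^2,$$
*and $\mathcal T_{n,d}$ is the only irreducible component of this dimension. More precisely,*
$$\dim(\mathcal G_{n,d}\smallsetminus\mathcal T_{n,d})\le D_n(d)-\lceil d/2\rceil+2.\tag{8}$$

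**Remarks 3.2.2.** (i) For $n=3$ the dimension is $\frac12(d+2)(d+3)+9$.

(ii) Every element of the largest component is tame, that is, a composition of affine and triangular maps.

(iii) The case $n=2$ is known, and it starts our induction. By [FM], the non-affine plane automorphisms fall into strata indexed by sequences $(d_1,\dots,d_m)$ with $d_i\ge2$. Such a stratum consists of maps of degree $\prod d_i$ and has dimension $6+\sum d_i$. The strata with $m=1$ consist of triangular maps composed with affine ones. If $m\ge2$ and $\prod d_i\le d$, then $\sum d_i\le\lfloor d/2\rfloor+2$. This gives (8) for $n=2$.

## 4. Proof of the result

By Proposition 3.1.1 it suffices to prove (8). Let $n\ge3$, and assume (8) in dimension $n-1$. Let $F\in\mathcal G_{n,d}$ satisfy
$$\delta(F)>D_n(d)-\lceil d/2\rceil+2.\tag{9}$$
We must show that $F\in\mathcal T_{n,d}$ when $d$ is large.

The right side of (9) increases with $d$, and (9) forces $\deg F$ to tend to infinity with $d$. We may therefore assume $\deg F=d$.

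Let $f$ be the homogenization of $F$, with $f_0=x_0^d$. By (9), the hypotheses of §2.1 hold with $\varepsilon=1/(n-1)!$. The Jacobian $J$ of $F$ is a constant. Put $k=k_2\langle J\rangle$, and let $U$ be given by Proposition 2.6.1. Then
$$\dim U=\delta(F/k)\ge h(d)-O(d^{n-2}).\tag{10}$$

### 4.1. The fibres are parallel lines

**Lemma 4.1.1.** *The curves $\sigma(C)$ are lines through a point $o$ at infinity.*

*Proof.* Restrict $U$ to a general hyperplane $P$. The field $\mathbf C(P)$ has degree $\alpha$ over $\mathbf C(Z)$. If $\alpha\ge2$, there are linear forms $l,l'$ on $P$ with $l/l'\notin\mathbf C(Z)$. The sum $lU+l'U$ is then direct, so $2\dim U\le h(d+1)$. This contradicts (10). Hence $\alpha=1$.

We now have $B_W\cdot C=d-\mu$ and $R\cdot C=n-1$. So some exceptional divisor $E$ with $E\cdot C>0$ satisfies
$$\operatorname{ord}_E(B_W)\ge a_E\,\frac{d-\mu}{n-1}.$$
By (3), every form in $W$ has multiplicity at least $(d-\mu)/(2n-2)$ at every point of $\sigma(E)$.

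If $\sigma(E)$ had positive dimension, it would meet $P$. The injectivity of restriction to $P$ would then give $\dim U\le h(d)-c\,d^{n-1}$, again contradicting (10). So $\sigma(E)$ is a point $o$.

This point lies on the general line $\sigma(C)$, because $E\cdot C>0$. It is a base point of $W$, which contains $x_0^d$. So it lies at infinity. ∎

The point $o$ is defined over $k_1$, because the fibration is. In §§4.2 and 4.3 we make a linear change of coordinates over $k_1$ in the source, so that the fibres are parallel to the $x_n$-axis. This changes $\delta(F)$ by a bounded amount and preserves (10). Put $y=(x_1,\dots,x_{n-1})$.

### 4.2. Their images are lines

**Lemma 4.2.1.** *We have $F=w(y)+x_nu(y)$, where $w$ and $u$ are polynomial vectors and $a=\deg u$ is bounded.*

*Proof.* Let $\theta\in\operatorname{Der}_k(\mathbf C)$. The field $v_\theta=\sum(\theta F_i)\,\partial/\partial F_i$ is polynomial, since $F$ is an automorphism. It is tangent to the fibres and has zero divergence. Hence $v_\theta=\varphi\,\partial/\partial x_n$ with $\varphi\in\mathbf C[y]$, that is,
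$$\theta F=\varphi(y)\,\frac{\partial F}{\partial x_n}.\tag{11}$$

Put $a=\deg(\partial F/\partial x_n)$. Then $\deg\varphi\le d-a$, so $\delta(F/k)\le h(d-a)$. Since $h(d)-h(d-a)\ge c\,a\,d^{n-2}$, inequality (10) shows that $a$ is bounded.

Write $F=w(y)+G$ with $G(y,0)=0$. The degree of $G$ is $a+1$, so $k\langle G\rangle$ has bounded transcendence degree over $k$. By (10) there is a derivation $\theta$ over $k\langle G\rangle$ with $\theta F\ne0$. For this $\theta$, the vector $\theta F=\theta w$ does not involve $x_n$. By (11), neither does $\partial F/\partial x_n$. ∎

### 4.3. The images are parallel

**Lemma 4.3.1.** *The vector $u$ is constant.*

*Proof.* Suppose that $a\ge1$. Reorder the components of $F$ so that $u_n\ne0$. Let $J$ denote the Jacobian in the present coordinates, and put $k_0=\overline{\mathbf Q}\langle u,J\rangle$. This field has bounded transcendence degree.

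Define a rational map $\Psi$ of $\mathbf C^{n-1}$ by
$$\Psi_i=w_i-\frac{w_nu_i}{u_n}\qquad(1\le i\le n-1).$$
Since $F(y,-w_n/u_n)=(\Psi(y),0)$, the map $\Psi$ is injective where $u_n\ne0$. So it is birational.

The map $F$ is the composite of $(y,x_n)\mapsto(y,t)$, where $t=w_n+x_nu_n$, with
$$(y,t)\longmapsto\bigl((\Psi_i+t\,u_i/u_n)_{i<n},\ t\bigr).$$
Computing Jacobians and setting $t=0$ gives $\operatorname{Jac}(\Psi)=J/u_n$.

Represent $\Psi$ by a tuple $\psi$ of coprime forms. Their degree is at most $d+a$. The entry $\psi_0$ divides the homogenization of $u_n$ times a power of $x_0$, so we can normalize it to have coefficients in $k_0$. Corollary 2.6.2 applies in dimension $n-1\ge2$ and gives
$$\delta(\psi/k_0)\le h_{n-2}(d)+O(d^{n-3}).$$

Now let $\theta$ be a derivation over $k_0\langle\psi\rangle$. From $\theta\Psi=0$ and $\theta u=0$ we get $\theta F=\theta w=(\theta w_n/u_n)\,u$. The entries of $u$ have no common factor, because $u$ is a column of the Jacobian matrix of $F$. So $\theta w_n/u_n$ is a polynomial, of degree at most $d-a$. Therefore
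$$\delta(F/k_0\langle\psi\rangle)\le h(d-1).$$

Adding these bounds, and using $h(d-1)+h_{n-2}(d)=h(d)$, we obtain
$$\delta(F)\le h(d)+O(d^{n-3}).$$
But (9) gives $\delta(F)\ge h(d)+h_{n-2}(d)-d/2-O(1)$. For $n\ge3$ and $d$ large, these two inequalities are incompatible. ∎

### 4.4. End of the proof

Return to the original coordinates. By Lemmas 4.2.1 and 4.3.1, the derivative of $F$ in the direction $o$ is a constant nonzero vector. Let $o'\in\mathbf P^{n-1}$ be its direction.

Choose a linear automorphism $A'$ sending the last coordinate axis to $o$, and a linear automorphism $A$ sending $o'$ to the last coordinate axis. We can take both to be defined over a field of transcendence degree at most $2(n-1)$. Then
$$A\circ F\circ A'=\bigl(F'(y),\ c_nx_n+p_n(y)\bigr),$$
with $F'\in\mathcal G_{n-1,d}$, with $c_n\ne0$ and with $\deg p_n\le d$. Consequently
$$\delta(F)\le2(n-1)+1+h(d)+\delta(F').$$
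By (7) and (9), this gives
$$\delta(F')>D_{n-1}(d)-\lceil d/2\rceil+2.$$
The induction hypothesis yields $F'\in\mathcal T_{n-1,d}$. Hence $F\in\mathcal T_{n,d}$. This proves (8), and Theorem 3.2.1. ∎
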